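\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\te}{\theta}
\newcommand{\e}{\varepsilon}
\newcommand{\h}{{\rm h}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\YY}{\mathbb Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fw}{\mathfrak w}
\newcommand{\se}{\mathsf e}
\newcommand{\sn}{\mathsf n}
\newcommand{\ls}{\lesssim}
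\newcommand{\fn}[1]{[\![#1]\!]}
\DeclareMathOperator*{\esup}{ess\,sup}

\begin{document}

\title[Stability of the 3-D plasma--vacuum interface]
{On the stability threshold of the 3-D plasma--vacuum interface for the viscous non-resistive MHD system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kruskal--Schwarzschild problem for a viscous, incompressible and perfectly conducting fluid in a three-dimensional infinite slab. The fluid is subject to gravity and is separated from a vacuum by a free surface without surface tension. Both magnetic fields are tangent to this surface. We prove that the flat equilibrium is globally and asymptotically stable when an explicit number $\Gamma_0$ is positive, for small perturbations which share its Lagrangian invariants, and that it is nonlinearly unstable when $\Gamma_0<0$. In particular, sheared horizontal fields suppress the Rayleigh--Taylor instability at the nonlinear level. The proof writes the system as a degenerate damped wave equation in Lagrangian coordinates adapted to the field lines, and establishes an $L^1$ in time Lipschitz estimate of the velocity.
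\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global stability of a layer of viscous, perfectly conducting fluid in contact with a vacuum magnetic field. The fluid fills the region $\Omega(t)\subset\R^3$ between the wall $\{x_3=-1\}$ and a free surface $\Sigma(t)$. The vacuum fills the region $\Omega'(t)$ between $\Sigma(t)$ and the wall $\{x_3=d\}$, where $d>0$. The equations are
\begin{equation}\label{mhd}
\left\{\begin{array}{ll}
\p_tu+u\cdot\na u-\Delta u+\na q=b\cdot\na b,\quad \dv u=0&\text{in }\Omega(t),\\
\p_tb+u\cdot\na b=b\cdot\na u,\quad \dv b=0&\text{in }\Omega(t),\\
\operatorname{curl}h=0,\quad\dv h=0,\quad h-H\in L^2&\text{in }\Omega'(t),\\
(q\,Id-\mathbb Du)n=\bigl(gx_3+\frac12|h|^2-\frac12|H|^2\bigr)n,\quad b\cdot n=h\cdot n=0&\text{on }\Sigma(t),\\
u=0,\ b_3=0\ \text{ on }\{x_3=-1\},\qquad h_3=0\ \text{ on }\{x_3=d\},
\end{array}\right.
\end{equation}
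and $\Sigma(t)$ moves with the velocity $u$. Here $b$ and $h$ are the magnetic fields, $H$ is a constant horizontal vector, $n$ is the unit normal, and $\mathbb Du=\na u+(\na u)^t$. The pressure $p$ enters through $q=p+\frac12|b|^2+gx_3-\frac12|H|^2$. The density, the viscosity and the depth have been scaled to one. The gravity is $-ge_3$ with $g\in\R$, so that for $g<0$ the fluid has to be held up by the magnetic field.

For any constant horizontal vector $B$, the system has the equilibrium
\begin{equation}\label{eq}
\Sigma(t)=\{x_3=0\},\qquad (u,q,b,h)=(0,0,B,H).
\end{equation}
Kruskal and Schwarzschild \cite{KS} found that parallel fields cannot stabilize it when $g<0$. Non-parallel fields can do so in the linear inviscid theory. Indeed the energy principle \cite{BFKK} (see \cite[Chapter 6]{GP}) predicts that the wave vector $\xi\in\R^2$ is stable when
\begin{equation}\label{Gam}
\Gamma(\xi):=g+\frac{(B\cdot\xi)^2}{|\xi|\tanh|\xi|}+\frac{(H\cdot\xi)^2}{|\xi|\tanh(d|\xi|)}
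\end{equation}
is positive. Since $\Gamma$ is nondecreasing along rays, its infimum is
\begin{equation}\label{Gam0}
\Gamma_0=g+\la_{\min}\bigl(B\otimes B+d^{-1}H\otimes H\bigr),
\end{equation}
where $B$ and $H$ are viewed as vectors of $\R^2$.

\medbreak
The nonlinear theory is delicate because $b$ is not diffused. In the whole space, global solutions near a constant field were constructed by Lin, Xu and Zhang \cite{LXZ} in 2-D, and by Xu and Zhang \cite{XZ} and Abidi and Zhang \cite{AZ} in 3-D. With fixed boundaries, Ren, Xiang and Zhang \cite{RXZ} treated a 2-D strip, and Tan and Wang \cite{TW} a 3-D slab crossed by the field. Cai, Han and Zhao \cite{CHZ} recently treated sheared fields in 2-D domains without boundary.

For viscous free surfaces without magnetic field or surface tension, we refer to Beale \cite{Be} and to Guo and Tice \cite{GT2,GT3}. The work closest to ours is that of Wang \cite{W}. He found the sharp nonlinear stability criterion for two viscous non-resistive fluids in a uniform field, with the heavier fluid on top. His stability theorem needs a field that crosses the interface, so that the magnetic tension controls the whole displacement by the Poincar\'e inequality. For a uniform horizontal field he proved instability. Transversality is also essential in the global result of Wang and Xin \cite{WX} for inviscid resistive fluids. Jiang, Jiang and Zhao \cite{JJZ} proved that a horizontal field can inhibit the Rayleigh--Taylor instability of a continuously stratified viscous fluid in 2-D. For ideal fluids with tangential fields, Sun, Wang and Zhang \cite{SWZ} proved local well-posedness of the 3-D plasma--vacuum problem under a non-collinearity condition, while the global results of Cai and Lei \cite{CL} and of Cai \cite{C} are two-dimensional.

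These works leave open whether \eqref{mhd} has global solutions near \eqref{eq}, even for $H=0$ and $g>0$, and whether magnetic shear suppresses the instability in the nonlinear problem. Our purpose is to answer both questions and to show that $\Gamma_0=0$ is the threshold.

\medbreak
We first describe the function spaces. Let $I=(-1,0)$, $\Omega=\R^2\times I$ and $\Sigma=\R^2\times\{0\}$. We write $\widehat f(\xi,y_3)$ for the Fourier transform in $y_\h=(y_1,y_2)$, and
$$k=|\xi|,\qquad \La=(1+k^2)^{1/2},\qquad \om=k/\La .$$
A number $\te\in(0,\frac12)$ is fixed throughout.

\begin{defi}\label{d1}
For $\xi\in\R^2$, an integer $j\ge0$ and a function $f$ on $I$, let $|f|_j=\sum_{i\le j}\La^{j-i}\|\p_3^if\|_{L^2}$. Let $|f|_{j+\te}$ be the norm of the real interpolation space of index $(\te,1)$ between $|\cdot|_j$ and $|\cdot|_{j+1}$. Thus, uniformly in $\xi$,
\begin{equation}\label{equiv}
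|f|_{j+\te}\sim\|f\|_{B^{j+\te}_{2,1}(I)}+\La^{j+\te}\|f\|_{L^2(I)} .
\end{equation}
For a function on $\Omega$ we set $\|f\|_s=\esup_\xi\La^3|\widehat f(\xi,\cdot)|_s$. The same notation is used with $(0,d)$ in place of $I$.
\end{defi}

These norms are finite for smooth functions with bounded support.

\begin{defi}\label{d2}
Initial data for \eqref{mhd} are called admissible if $u_0$ is divergence free and vanishes on $\{x_3=-1\}$, and if $\Omega(0)=X_0(\Omega)$ and $b_0\circ X_0=B\cdot\na X_0$ for a diffeomorphism $X_0=y+Y_0$ with
\begin{equation}\label{adm}
\det\na X_0=1,\qquad Y_0|_{y_3=-1}=0,\qquad \p_1X_0\cdot\p_3X_0=\p_2X_0\cdot\p_3X_0=0\ \text{ on }\Sigma .
\end{equation}
Their size is $\|Y_0\|_{2+\te}+\|Y_1\|_{2+\te}$, where $Y_1=u_0\circ X_0$.
\end{defi}

We denote by $X(t,y)$ the flow of $u$ with $X(0)=X_0$. Our main theorem is the following.

\begin{thm}\label{t1}
Let $g\in\R$, $d>0$, and let $B\ne0$ and $H$ be horizontal vectors.

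(1) If $\Gamma_0>0$, there are $\e_0,C>0$ such that, for all admissible data of size $\e\le\e_0$, \eqref{mhd} has a global strong solution. The surface $\Sigma(t)$ is the graph of a function $\phi(t)$, and
$$\sup_{t\ge0}\bigl(\|X(t)-y\|_{2+\te}+\|X_t(t)\|_\te\bigr)+\int_0^\infty\bigl(\|\na u\|_{L^\infty}+\|\phi\|_{L^\infty}\bigr)dt\le C\e .$$
Moreover, as $t\to\infty$,
$$\|u(t)\|_{L^2}+\|b(t)-B\|_{H^1\cap L^\infty}+\|h(t)-H\|_{L^2}+\|\phi(t)\|_{W^{1,\infty}}\to0 .$$

(2) If $\Gamma_0<0$, there is $\delta_1>0$ with the following property. For every small $\e>0$ there are admissible data of size at most $C\e$, with $Y_0=0$, and a strong solution on an interval $[0,T]$ with $T\le C|\log\e|$, such that
$$\|X(T)-y\|_0+\|X_t(T)\|_0\ge\delta_1 .$$
\end{thm}

\begin{rmk}\label{r1}
(1) If $B$ and $H$ are collinear, and in particular if $H=0$, then $\Gamma_0=g$. Otherwise $\Gamma_0>0$ holds for any given $g$ once both fields are multiplied by a large enough factor. The threshold does not involve the viscosity.

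(2) Every divergence free velocity that vanishes on the wall, imposed on the equilibrium, is admissible. Displaced data are constructed in Remark \ref{r2}. The conditions of Definition \ref{d2} prescribe quantities that the evolution conserves (see Section \ref{s2}). They are therefore necessary in order that $X(t)\to y$ in $C^1$ and $b\to B$ uniformly. Except for the last condition in \eqref{adm}, which is specific to tangential fields, they are the conditions imposed in \cite{W}.

(3) The solutions are unique in the class given in Theorem \ref{t2}. We make no claim about non-admissible data, about the case $\Gamma_0=0$, or about rates of decay.
\end{rmk}

We take from \cite{AZ}, and its predecessors \cite{LXZ,XZ}, the following idea. In Lagrangian coordinates which straighten the field lines, the system becomes a damped wave equation whose elastic part acts in one direction only. A dyadic analysis of this equation bounds the velocity in $L^1(\R^+;{\rm Lip})$. Here the dyadic decomposition is that of the Stokes operator. Gravity and the vacuum field add a large term of indefinite sign, which does not commute with this operator but has rank one for each $\xi$. We treat it in Section \ref{s4}. The nonlinear tangential stress is handled by integrating that boundary condition exactly in time, and by removing the resulting constraint with a corrector in Section \ref{s5}. We mention that $L^1$ in time estimates were used for viscous free boundary problems in \cite{DHMT}, and that weighted $L^\infty$ norms in frequency were used for the Navier--Stokes system in \cite{LS}.

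\medbreak
\noindent{\bf Notation.} Constants implied by $\ls$ and $\sim$ depend only on $g,d,B,H,\te$, and never on $\xi$ or on the time interval. At fixed $\xi$ we often omit the hats, $\na$ stands for $(i\xi,\p_3)$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ refer to $L^2(I)$. Such statements are meant for almost every $\xi$, so we may assume $\xi_1\neq0$. Functions of $\xi$ also denote the corresponding Fourier multipliers. For time dependent functions on a slab and on $\Sigma$ respectively, we put
$$\|f\|_{s,p}=\esup_\xi\La^3\bigl\||\widehat f|_s\bigr\|_{L^p_t},\qquad [f]_{s,p}=\esup_\xi\La^{s+\frac52}\|\widehat f\|_{L^p_t}.$$
The weaker norms $\|f\|^*_{s,p}$ and $[f]^*_{s,p}$ carry an additional factor $\om$. Finally, $\chi\in C_c^\infty(-1,1)$ is a fixed real function equal to $1$ near $0$.

\section{Lagrangian formulation of \eqref{mhd}}\label{s2}

After a rotation, $B=B_1e_1$ with $B_1>0$. We write $X=y+Y$ and $\eta=Y_3|_\Sigma$. Let $\cC$ be the adjugate matrix of $\na X=(\p_jX_i)$, and let $N=\p_1X\times\p_2X$. For any map $X$ and any first order derivative $\p$, one has
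\begin{equation}\label{piola}
\dv(\cC e_i)=0,\qquad \p\det\na X=\dv(\cC\p Y),\qquad (\cC v)_3=N\cdot v .
\end{equation}

For a solution of \eqref{mhd}, the quantities $\det\na X$, $X|_{y_3=-1}$ and $(\na X)^{-1}b\circ X$ do not depend on time. For admissible data we get, as in \cite{AZ},
\begin{equation}\label{frozen}
b\circ X=B_1\p_1X,\qquad (b\cdot\na b)\circ X=B_1^2\p_1^2Y .
\end{equation}

There is one more invariant on $\Sigma$. Define $s_1,s_2$ by requiring that $\nu=\p_3X+s_1\p_1X+s_2\p_2X$ be normal to $\Sigma(t)$. Differentiating $\nu\cdot\p_\alpha X=0$ in time gives
$$(\mathbb Du)\nu\cdot\p_\alpha X+\sum_{\beta=1}^2\p_ts_\beta\,\p_\beta X\cdot\p_\alpha X=0,\qquad\alpha=1,2 .$$
Hence the tangential stress vanishes if and only if $\p_ts_1=\p_ts_2=0$. Under \eqref{adm}, the tangential part of the stress condition is thus equivalent to
\begin{equation}\label{orth}
\p_\alpha X\cdot\p_3X=0\quad\text{on }\Sigma\text{ for all }t,\qquad\alpha=1,2 .
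\end{equation}
In that case $\p_3X$ is normal, and $n\cdot(\mathbb Du)n=2\p_3X\cdot\p_3Y_t/|\p_3X|^2$.

We now turn to the vacuum. For $f$ defined on $\Sigma$, let $\widehat{Ef}=\widehat f(\xi)\chi(\La y_3/d)$ for $0<y_3<d$. Put $\widetilde X=y+E(Y|_\Sigma)$, and let
$$\mathcal A=(\na\widetilde X)^{-1},\qquad\widetilde\cC=\det(\na\widetilde X)\mathcal A,\qquad M=\widetilde\cC\mathcal A^t .$$
As $h$ is curl free, $h\circ\widetilde X=H+\mathcal A^tU$ with $U$ a gradient. The other equations for $h$ say that $MU+(\widetilde\cC-Id)H$ is divergence free and tangent to both boundaries. If $\mathbb Q$ is the orthogonal projection of $L^2(\R^2\times(0,d))$ onto gradients, this means
\begin{equation}\label{vac}
U+\mathbb Q\bigl((M-Id)U\bigr)=-\mathbb Q\bigl((\widetilde\cC-Id)H\bigr)=-\mathcal L(H\cdot N),
\end{equation}
where
$$\widehat{\mathcal Lf}=-\widehat f(\xi)\,\na\frac{\cosh(k(d-y_3))}{k\sinh(kd)} .$$
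The second equality in \eqref{vac} holds because, by \eqref{piola}, $(\widetilde\cC-Id)H$ is divergence free, with third component $H\cdot N$ on $\Sigma$ and $0$ at $y_3=d$.

The magnetic pressure in \eqref{mhd} becomes $P=(H\cdot\mathcal A^tU+\frac12|\mathcal A^tU|^2)|_\Sigma$. The linear parts of $U$ and $P$ are $U^\ell=\mathcal L(H\cdot\na_\h\eta)$ and $P^\ell=H\cdot U^\ell|_\Sigma$. Therefore
$$g\eta+P^\ell=\kappa\eta,\qquad \kappa(\xi):=g+\frac{(H\cdot\xi)^2}{k\tanh(kd)} .$$

We multiply the momentum equation by $(\na X)^t$ and keep the letter $q$ for $q\circ X$. With $\tau(Y)=\p_3Y_\h+\na_\h Y_3$, the problem takes the form
\begin{equation}\label{lag}
\left\{\begin{array}{ll}
Y_{tt}-\Delta Y_t-B_1^2\p_1^2Y+\na q=f(Y),\quad\dv Y=R_0&\text{in }\Omega,\\
\tau(Y)=R_\h,\quad q-2\p_3\p_tY_3-\kappa Y_3=G(Y)&\text{on }\Sigma,\\
Y|_{y_3=-1}=0,\qquad(Y,Y_t)|_{t=0}=(Y_0,Y_1),
\end{array}\right.
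\end{equation}
where
\begin{equation}\label{src}
\begin{aligned}
&R_0=1+\dv Y-\det\na X,\qquad R_\h=-(\p_1Y\cdot\p_3Y,\ \p_2Y\cdot\p_3Y),\\
&f(Y)=\dv\bigl((\cC\cC^t-Id)\na Y_t\bigr)-(\na Y)^t\bigl(Y_{tt}-\dv(\cC\cC^t\na Y_t)-B_1^2\p_1^2Y\bigr),\\
&G(Y)=2\bigl(|\p_3X|^{-2}\p_3X-e_3\bigr)\cdot\p_3Y_t+P-P^\ell .
\end{aligned}
\end{equation}
Note that $R=(R_0,R_\h)$ is a polynomial in $\na Y$ without constant or linear part.

For $0<T\le\infty$ and a function of $(t,y_3)$, we define at fixed $\xi$
\begin{align*}
\fn{Y}&=\sup_{t<T}\bigl(|Y|_{2+\te}+|Y_t|_\te\bigr)+\int_0^T\bigl(|Y_t|_{2+\te}+|Y_{tt}|_\te+\xi_1^2|Y|_\te\bigr)dt,\\
\fn{Y}_+&=\fn{Y}+\om\,\fw\,\La^{\frac12+\te}\int_0^T|Y_3(t,0)|\,dt,\qquad\fw:=1+\frac{(B\cdot\xi)^2+(H\cdot\xi)^2}{\La}.
\end{align*}
Let $\YY_T$ be the Banach space of real vector fields which vanish at $y_3=-1$ and for which $\|Y\|_{\YY_T}=\esup_\xi\La^3\fn{\widehat Y}_+$ is finite. We drop the index $T$ when it plays no role. By a solution of \eqref{lag} we mean a pair with $Y\in\YY_T$ and $\|\na q\|_{\te,1}<\infty$.

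\begin{thm}\label{t2}
Let $(Y_0,Y_1)$ come from admissible data.

(1) If $\Gamma_0>0$ and the size $\e$ of the data is small enough, then \eqref{lag} has a global solution with $\|Y\|_{\YY_\infty}+\|\na q\|_{\te,1}\ls\e$, and
\begin{equation}\label{dec}
\|Y(t)\|_{H^2\cap W^{1,\infty}}+\|Y_t(t)\|_{L^2}\to0\quad\text{as }t\to\infty .
\end{equation}

(2) If $\Gamma_0<0$, the assertion (2) of Theorem \ref{t1} holds for \eqref{lag}.

(3) In both cases there is $\delta_0>0$, independent of $T$, such that \eqref{lag} has at most one solution with $\|Y\|_{\YY_T}\le\delta_0$. The solutions in (1) and (2) obey this bound.
\end{thm}

\section{Estimates related to the function spaces}\label{s3}

The following facts are immediate from Definition \ref{d1}:
\begin{equation}\label{elem}
\begin{aligned}
&|\na f|_s+\La|f|_s\ls|f|_{s+1},\qquad |f|_{1+\te}^2\ls|f|_\te|f|_{2+\te},\\
&|\chi(\La\,\cdot)|_s\ls\La^{s-\frac12},\qquad \|f\|_{L^\infty}\ls\La^{\frac12-s}|f|_s\quad\text{for }s\ge1 .
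\end{aligned}
\end{equation}
They give $[f|_\Sigma]_{s,p}\ls\|f\|_{s,p}$ for $s\ge1$, and $\|Ef\|_{s,p}\ls[f]_{s,p}$. The formula for $\mathcal L$ gives $\|\mathcal Lf\|^*_{s,p}\ls[f]_{s,p}$. If $\mathbb QF=\na\Psi$, then $\|\na\Psi\|_{L^2}\le\|F\|_{L^2}$ and $\p_3^2\Psi=k^2\Psi+\dv F$. So $\mathbb Q$ is uniformly bounded for $|\cdot|_0$, $|\cdot|_1$, $|\cdot|_2$, and hence for $|\cdot|_\te$ and $|\cdot|_{1+\te}$.

We shall often use the operator
$$Jf(y_3)=\int_{-1}^{y_3}e^{-k(y_3-z)}f(z)\,dz .$$
It satisfies $\p_3J=1-kJ$ and $\|Jf\|\ls\La^{-1}\|f\|$. Therefore, for $s\in\{\te,1+\te\}$,
\begin{equation}\label{J}
|Jf|_{s+1}\ls|f|_s,\qquad |Jf(0)|\ls\La^{-\frac12}\|f\|,\qquad|Jf|_\te\ls\|f\|_{L^1(I)} .
\end{equation}
For the last bound, note that the kernel, as a function of $y_3$, is bounded in $BV(I)\subset B^\te_{2,1}(I)$ and has $L^2$ norm $\ls\La^{-1/2}$. We also record that
\begin{equation}\label{Jdiv}
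J\dv V=V_3+J(i\xi\cdot V_\h-kV_3)\qquad\text{if }V_3(-1)=0 .
\end{equation}

\begin{lem}\label{prod}
Let $s\in\{\te,1+\te\}$ and $\frac1p=\frac1{p_1}+\frac1{p_2}\le1$. Then
\begin{gather*}
\|f_1f_2\|_{s,p}\ls\|f_1\|_{1+\te,p_1}\|f_2\|_{s,p_2},\qquad[f_1f_2]_{s,p}\ls[f_1]_{s,p_1}[f_2]_{s,p_2},\\
\|J(f_1f_2)\|_{\te,p}\ls\|f_1\|_{\te,p_1}\|f_2\|_{\te,p_2}.
\end{gather*}
Each inequality remains true if one of the two norms on the right is starred, or if all three norms are starred.
\end{lem}

\begin{proof}
The space $B^{1+\te}_{2,1}(I)$ multiplies $B^s_{2,1}(I)$. Using \eqref{equiv}, the last bound in \eqref{elem} and $\La(\xi+\xi')^s\ls\La(\xi)^s+\La(\xi')^s$, we get $|f_1f_2|_s\ls|f_1|_{1+\te}|f_2|_s$, where the three norms are taken at $\xi+\xi'$, $\xi$ and $\xi'$. Likewise $|J(f_1f_2)|_\te\ls|f_1|_\te|f_2|_\te$ by \eqref{J}. By the inequalities of Minkowski and H\"older, it remains to check that for $\sigma>2$
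$$\La^{-\sigma}*(\om^{-1}\La^{-\sigma})\ls\La^{-\sigma},\qquad(\om^{-1}\La^{-\sigma})*(\om^{-1}\La^{-\sigma})\ls\om^{-1}\La^{-\sigma}.$$
The function $\om^{-1}\La^{-\sigma}$ is radially decreasing and integrable on $\R^2$, and its values at $\xi/2$ and $\xi$ are comparable. This gives the second bound, and the first one for $k\ge1$. For $k\le1$ the first one follows from integrability.
\end{proof}

Since $N\cdot\p_1X=0$, we have on $\Sigma$
\begin{equation}\label{varpi}
\varpi:=(N-e_3)\cdot\p_1Y=-N_1-\p_1\eta=\p_1\eta\,\p_2Y_2-\p_1Y_2\,\p_2\eta .
\end{equation}

\begin{lem}\label{aux}
For $Y\in\YY$ one has
\begin{gather*}
\|Y_t\|_{1+\te,2}+\|\p_1Y\|_{1+\te,2}+[\eta]^*_{1+\te,1}+[\na_\h\eta]_{\te,1}+[\om^{-1}\p_1^2\eta]_{\te,1}\ls\|Y\|_\YY,\\
[\varpi]_{1+\te,2}+[\om^{-1}\p_1\varpi]_{\te,1}\ls\|Y\|_\YY^2 .
\end{gather*}
If $H_2\ne0$, then also $[\na_\h\eta]_{1+\te,1}\ls\|Y\|_\YY$.
\end{lem}

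\begin{proof}
The $L^2_t$ bounds follow from the interpolation inequality in \eqref{elem}. The bounds on $\eta$ follow from $k=\om\La$, $\fw\ge1$ and $\om^{-1}\xi_1^2\ls\om\fw\La$, and from $\fw\sim\La$ when $H_2\neq0$. Lemma \ref{prod} and \eqref{varpi} then bound $[\varpi]_{1+\te,2}$ and $[\varpi]_{\te,1}$. Next,
$$\p_1\varpi=\p_1^2\eta\,\p_2Y_2+\p_1\eta\,\p_1\p_2Y_2-\p_2\eta\,\p_1^2Y_2-\p_1Y_2\,\p_1\p_2\eta .$$
We apply Lemma \ref{prod} with $s=\te$, taking $(p_1,p_2)=(1,\infty)$ in the first three terms and $(2,2)$ in the last. This bounds $[\p_1\varpi]_{\te,1}$. We conclude by $\om^{-1}|\xi_1|\ls1+|\xi_1|$.
\end{proof}

We next introduce the Stokes operator at fixed $\xi$. Let
$$\cH=\{v\in L^2(I)^3:\ \dv v=0,\ v_3(-1)=0\},\qquad\cV=\{v\in\cH\cap H^1:\ v(-1)=0\},$$
and let $\mathbb P$ be the orthogonal projection onto $\cH$. Then $\cH^\perp=\{\na\pi:\pi\in H^1,\ \pi(0)=0\}$. The vector
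$$\se=\na\frac{\cosh(k(y_3+1))}{\cosh k}\in\cH$$
satisfies
\begin{equation}\label{e}
\langle v,\se\rangle=v_3(0)\ \text{ for }v\in\cH,\qquad\|\se\|^2=k\tanh k\sim\om^2\La,\qquad|\se|_1\ls\La\|\se\| ,
\end{equation}
and $\mathbb P\na\pi=\pi(0)\se$ for all $\pi\in H^1$. We put $\sn=\se/\|\se\|$. Let $A$ be the self-adjoint operator on $\cH$ associated with the form $\fa(v)=\frac12\|\mathbb Dv\|^2$ on $\cV$.

We use two classical facts on the slab $\Omega$ (see \cite{Be,GT2}). The first is Korn's inequality $\|v\|_{H^1}\ls\|\mathbb Dv\|_{L^2}$ for $v$ vanishing at $y_3=-1$. The second concerns the problem
$$-\Delta v+\na\pi=F,\quad\dv v=0,\quad v|_{y_3=-1}=0,\quad(\pi Id-\mathbb Dv)e_3|_\Sigma=0 .$$
Its weak solution obeys $\|v\|_{H^{j+2}}+\|\pi\|_{H^{j+1}}\ls\|F\|_{H^j}$ for $j=0,1$. Both facts are invariant under horizontal translations, so they hold frequency by frequency:
\begin{equation}\label{stokes}
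\fa(v)\sim|v|_1^2,\qquad A\ge c\La^2,\qquad|v|_{j+2}\ls|Av|_j\quad(j=0,1).
\end{equation}
Integrating by parts, we find
\begin{equation}\label{A}
D(A)=\{v\in\cV\cap H^2:\ \tau(v)(0)=0\},\qquad Av=-\mathbb P\Delta v+2\p_3v_3(0)\,\se .
\end{equation}
Let $\Pi_j$ be the spectral projection of $A^{1/2}$ on $[2^j,2^{j+1})$. We define $\cD^s\subset\cH$ by the norm $\|v\|_{\cD^s}=\sum_j2^{js}\|\Pi_jv\|$.

\begin{lem}\label{LP}
One has $|v|_s\ls\|v\|_{\cD^s}$ for $s\in\{\te,2+\te\}$, and $\|\mathbb PF\|_{\cD^\te}\ls|F|_\te$. In particular $\|\sn\|_{\cD^\te}\ls\La^\te$, and $\|Av\|_{\cD^\te}\ls|v|_{2+\te}$ for $v\in D(A)$.
\end{lem}

The proof, which uses $\te<\frac12$, is given in Appendix \ref{app}.

\section{$L^1$ in time estimate for the linearized system}\label{s4}

In this section $\xi$ is fixed and $\beta=B_1|\xi_1|$. We consider
\begin{equation}\label{lin}
\left\{\begin{array}{ll}
Z_{tt}-\Delta Z_t+\beta^2Z+\na q=f,\quad\dv Z=0&\text{in }I,\\
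\tau(Z)=0,\quad q-2\p_3\p_tZ_3-\kappa Z_3=G&\text{at }y_3=0,\\
Z|_{y_3=-1}=0,\qquad(Z,Z_t)|_{t=0}=(Z_0,Z_1).
\end{array}\right.
\end{equation}
By \eqref{e}, \eqref{A} and the description of $\cH^\perp$, this is equivalent to
\begin{equation}\label{abs}
Z_{tt}+AZ_t+KZ=F,\qquad F=\mathbb Pf-G\se,\qquad K=\beta^2+\kappa_0\langle\cdot,\sn\rangle\sn,
\end{equation}
where $\kappa_0=\kappa\|\se\|^2$. The operator $K$ equals $\beta^2$ on $\sn^\perp$, and
$$K\sn=\kappa_1\sn,\qquad\kappa_1=\beta^2+\kappa_0=\|\se\|^2\,\Gamma(\xi).$$
We always have $|\kappa|\ls\fw\ls\La$. If $\Gamma_0>0$, then $\Gamma\ge\max(\Gamma_0,(\Gamma-g)-|g|)$, so that $\Gamma\sim1+(\Gamma-g)\sim\fw$. In that case
\begin{equation}\label{K}
\kappa_1\sim\om^2\La\fw,\qquad|\kappa_0|\ls\kappa_1,\qquad0\le K\le C\La^2 .
\end{equation}

\begin{prop}\label{plin}
Assume $\Gamma_0>0$. Let $Z_0\in D(A)$ and $Z_1\in\cH$. Whenever the right-hand side below is finite, \eqref{lin} has a unique solution, and
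\begin{equation}\label{L1}
\fn{Z}_++\int_0^T|\na q|_\te\,dt\ls|Z_0|_{2+\te}+|Z_1|_\te+\int_0^T\bigl(|f|_\te+\om\La^{\frac12+\te}|G|\bigr)dt .
\end{equation}
\end{prop}

The proof rests on two elementary lemmas, which are also proved in Appendix \ref{app}. For $0<\delta\le\pi/6$, let $S_\delta=\{\la\ne0:|\arg\la|\le\frac\pi2+\delta\}$.

\begin{lem}\label{coer}
For each $C_0$ there are $\delta,c>0$ such that, if $x,a,z\ge0$, $xz\le C_0^2a^2$ and $\la\in S_\delta$, then
$|\la x+a+z/\la|\ge c\bigl(|\la|x+a+z/|\la|\bigr)$.
\end{lem}

\begin{lem}\label{lap}
Let $\zeta$ be continuous and exponentially bounded on $\R^+$. Suppose that its Laplace transform extends holomorphically to $S_\delta$, with $|\widetilde\zeta(\la)|\le C'(1+|\la|)^{-2}$ for some $C'$. Then
$\|\zeta\|_{L^1(\R^+)}\le C_\delta\int_{\p S_\delta}|\widetilde\zeta'(\la)||d\la|$, where $C_\delta$ does not depend on $C'$.
\end{lem}

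\begin{proof}[Proof of Proposition \ref{plin}]
Extending $f$ and $G$ by zero, we may take $T=\infty$.

\smallskip
\noindent$\bullet$ \underline{The equation without the surface term.}
Let $\mathcal K_a$ solve $\mathcal K''+a\mathcal K'+\beta^2\mathcal K=0$ with $\mathcal K(0)=0$ and $\mathcal K'(0)=1$. For $a\ge c\La^2$ we have
$$a|\mathcal K_a(t)|\ls e^{-c'\beta^2t/a},\qquad|\mathcal K_a'(t)|\ls e^{-c'at}+\beta^2a^{-2}e^{-c'\beta^2t/a}.$$
Indeed, if $a\ge4\beta$, the characteristic roots are real, comparable to $-a$ and $-\beta^2/a$, and their distance is comparable to $a$. If $a<4\beta$, then $\beta\ls\La$ forces $a\sim\beta\sim1$, and the decay is uniformly exponential.

We apply these bounds on the range of $\Pi_j$, where $a\sim2^{2j}$, multiply by $2^{j\te}$ and sum over $j$. By Duhamel's formula and Lemma \ref{LP}, the solution of $Z_{tt}+AZ_t+\beta^2Z=F$ with data $(0,Z_1)$ satisfies
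\begin{equation}\label{comm}
\fn{Z}\ls\|Z_1\|_{\cD^\te}+\|F\|_{L^1_t(\cD^\te)} .
\end{equation}
Here $Z_{tt}$ is estimated from the equation. This is the analogue of \cite[Lemma 4.1]{AZ}. Since $K-\beta^2$ is bounded on $\cH$ and on $\cD^\te$, a Volterra iteration now gives, for any $g$, a unique and exponentially bounded solution of \eqref{abs} with data $(0,Z_1)$.

\smallskip
\noindent$\bullet$ \underline{The estimate of the surface displacement.}
Let $Z$ solve \eqref{abs} with $F=0$ and $Z_0=0$, and let $\zeta=\langle Z,\sn\rangle$. We claim that
\begin{equation}\label{key}
\kappa_1\|\zeta\|_{L^1(\R^+)}\ls\|Z_1\| .
\end{equation}
By \eqref{stokes} and \eqref{K}, Lemma \ref{coer} applies, with one $\delta$ independent of $\xi$, to the triples
$$(1,a,\beta^2),\qquad\bigl(\|v\|^2,\fa(v),\beta^2\|v\|^2\bigr),\qquad\bigl(\|v\|^2,\fa(v),\langle Kv,v\rangle\bigr),$$
where $v\in\cV$, and $a=\La^2$ or $a$ lies in the spectrum of $A$. For $\la\in S_\delta$ put
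$$r=|\la|,\qquad\mu=\la+\frac{\beta^2}\la,\qquad\rho=r+\frac{\beta^2}r,\qquad m_a(\la)=\frac{\mu+\La^2}{\mu+a}.$$
The first triple gives $|\mu+a|\sim\rho+a$. Since $|\mu'|\le\rho/r$, we get $|m_a|\ls1$ and
\begin{equation}\label{ma}
\int_{\p S_\delta}|m_a'||d\la|\ls\int_0^\infty\Bigl(\frac{ar}{(r+a)^2}+\frac{a\beta^2/r}{(\beta^2/r+a)^2}\Bigr)\frac{dr}r=2 .
\end{equation}
Consider the functions $\psi(\la)=\langle m_A(\la)Z_1,\sn\rangle$ and $\vartheta(\la)=\langle m_A(\la)\sn,\sn\rangle$. By the spectral theorem and \eqref{ma},
\begin{equation}\label{psi}
\sup_{S_\delta}|\psi|+\int_{\p S_\delta}|\psi'||d\la|\ls\|Z_1\|,\qquad\sup_{S_\delta}|\vartheta|+\int_{\p S_\delta}|\vartheta'||d\la|\ls1 .
\end{equation}
The Laplace transform of \eqref{abs} reads $\la(\mu+A)\widetilde Z+\kappa_0\widetilde\zeta\sn=Z_1$. Applying $m_A$ and pairing with $\sn$, we find
$$\mathfrak D\,\widetilde\zeta=\psi,\qquad\mathfrak D(\la):=\la^2+\La^2\la+\beta^2+\kappa_0\vartheta(\la).$$

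Let us bound $\mathfrak D$ from below. Put $v=(\mu+A)^{-1}\sn$ and $s=\langle v,\sn\rangle$, so that $\vartheta=(\mu+\La^2)s$ and $\bar s=\mu\|v\|^2+\fa(v)$. Since $\|\sn\|_{\cD^\te}\ls\La^\te$, at least half of the spectral measure of $\sn$ lies in $[0,C\La^2]$. The second triple therefore yields
$$|s|\gtrsim\rho\|v\|^2+\fa(v)\gtrsim\langle(\rho+A)^{-1}\sn,\sn\rangle\gtrsim(\rho+\La^2)^{-1},$$
that is, $|\vartheta|\gtrsim1$. Next, $(\la+A+K/\la)v=(1+\kappa_0s/\la)\sn$. We pair this with $v$ and use the third triple. As $\|v\|\ge|s|$ and $\langle Kv,v\rangle\ge\kappa_1|s|^2$, we obtain
$$|1+\kappa_0s/\la|\,|s|\gtrsim(r+\La^2+\kappa_1/r)|s|^2 .$$
Since $\mathfrak D=\la\vartheta s^{-1}(1+\kappa_0s/\la)$, it follows that
\begin{equation}\label{D}
|\mathfrak D(\la)|\gtrsim r^2+\La^2r+\kappa_1\qquad\text{on }S_\delta .
\end{equation}
Hence $\kappa_1/\mathfrak D$ is bounded. By \eqref{K}, \eqref{psi} and \eqref{D},
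$$\int_{\p S_\delta}\Bigl|\Bigl(\frac{\kappa_1}{\mathfrak D}\Bigr)'\Bigr||d\la|\ls\int_0^\infty\frac{\kappa_1(2r+\La^2)\,dr}{(r^2+\La^2r+\kappa_1)^2}+\frac{|\kappa_0|}{\kappa_1}\int_{\p S_\delta}|\vartheta'||d\la|\ls1 .$$
Lemma \ref{lap}, applied to $\kappa_1\widetilde\zeta=\psi\,\kappa_1/\mathfrak D$, now gives \eqref{key}.

\smallskip
\noindent$\bullet$ \underline{The closure of the estimate.}
For the same solution, \eqref{e}, \eqref{K} and \eqref{key} give
$$\om\fw\La^{\frac12+\te}\int_0^\infty|Z_3(t,0)|\,dt+\|\kappa_0\zeta\sn\|_{L^1_t(\cD^\te)}\ls\La^\te\|Z_1\|\ls\|Z_1\|_{\cD^\te}.$$
So \eqref{comm}, with the force $-\kappa_0\zeta\sn$, shows that $\fn{Z}_+\ls\|Z_1\|_{\cD^\te}$. By Duhamel's formula, every solution of \eqref{abs} with $Z_0=0$ satisfies
\begin{equation}\label{duh}
\fn{Z}_+\ls\|Z_1\|_{\cD^\te}+\|F\|_{L^1_t(\cD^\te)} .
\end{equation}
For general $Z_0$ we subtract $e^{-\La^2t}Z_0$. This adds $\La^2Z_0$ to $Z_1$ and $-e^{-\La^2t}(\La^4-\La^2A+K)Z_0$ to $F$. By Lemma \ref{LP}, both contributions to \eqref{duh}, as well as $\fn{e^{-\La^2t}Z_0}_+$, are $\ls|Z_0|_{2+\te}$. The same lemma gives $\|F\|_{\cD^\te}\ls|f|_\te+\om\La^{\frac12+\te}|G|$. Finally $\na q$ is read off from \eqref{lin}, and \eqref{L1} follows.
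\end{proof}

\section{The corrector for the nonlinear constraints}\label{s5}

Let $\mathcal F$ be a map defined near the origin of $\YY$. We say that $\mathcal F$ is \emph{quadratic} in a given norm if $\mathcal F(0)=0$ and
$$\|\mathcal F(Y)-\mathcal F(Y')\|\ls(\|Y\|_\YY+\|Y'\|_\YY)\|Y-Y'\|_\YY .$$
In this section and the next we write only the bounds by $\|Y\|^2_\YY$. Each of them is obtained by composing bounded multilinear maps and Neumann series, and uses no equation for $Y$. The bounds for differences therefore follow in the same way. All the maps are causal: their values on $[0,t]$ depend only on $Y|_{[0,t]}$.

\begin{prop}\label{pcor}
There is a map $Y\mapsto W=\cW(Y)$, quadratic in $\YY$, such that
$$\dv W=R_0\ \text{ in }\Omega,\qquad\tau(W)=R_\h\ \text{ on }\Sigma .$$
If $Y(0)=0$, then $W(0)=W_t(0)=0$.
\end{prop}

\begin{proof}
\noindent$\bullet$ \underline{The estimate of $JR$.} We claim that
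\begin{equation}\label{JR}
\La^3\fn{J\widehat R}\ls\|Y\|_\YY^2 .
\end{equation}
Lemma \ref{prod} and \eqref{J} bound $\|JR\|_{2+\te,\infty}$ and $\|JR_t\|_{2+\te,1}$. Consider one component of $R$, and let $a_{ij}$ be its derivative with respect to $\p_jY_i$, so that $\|a_{ij}\|_{1+\te,\infty}\ls\|Y\|_\YY$. If $v$ vanishes at $y_3=-1$, we write $a_{ij}\p_jv_i=\p_j(a_{ij}v_i)-(\p_ja_{ij})v_i$. Then \eqref{Jdiv} and Lemma \ref{prod} give
$$\|J(a_{ij}\p_jv_i)\|_{\te,p}\ls\|Y\|_\YY\|v\|_{\te,p}.$$
Taking $v=Y_t$, we bound $\|JR_t\|_{\te,\infty}$. For $\p\in\{\p_t,\p_1\}$ we have
$$\p^2R=a_{ij}\p_j\p^2Y_i+R''(\na Y)(\na\p Y,\na\p Y).$$
For the first term we take $v=\p^2Y$ and $p=1$. For the second we use the third inequality of Lemma \ref{prod} and $\|\na\p Y\|_{\te,2}\ls\|Y\|_\YY$. These computations are justified by mollifying $Y$ in $(t,y_\h)$, which preserves the condition at $y_3=-1$. This proves \eqref{JR}.

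\smallskip
\noindent$\bullet$ \underline{The solution of the constraints.} At fixed $\xi$, let $\Psi=(J^2+2kJ^3)R_\h$ and
$$W^1=\bigl(-i\xi J^2R_0+\p_3\Psi,\ (J+kJ^2)R_0-i\xi\cdot\Psi\bigr).$$
Since $\p_3J=1-kJ$, and since $kJ$ is bounded for $|\cdot|_\te$ and $|\cdot|_{2+\te}$, this field vanishes at $y_3=-1$ and $\fn{W^1}\ls\fn{JR}$. A direct computation gives
$$\dv W^1=R_0,\qquad\tau(W^1)=R_\h+r^\flat,\qquad W^1_3=JR_0+w^\flat,$$
with
$$r^\flat=2ik\xi J^2R_0+(2k^3J^3-3k^2J^2)R_\h+\xi(\xi\cdot\Psi),\qquad w^\flat=kJ^2R_0-i\xi\cdot\Psi .$$

We remove the traces of $r^\flat$ and $w^\flat$ by fixed profiles. For $(r,w)\in\mathbb C^2\times\mathbb C$, let
$$\Phi(r,w)=(\p_3\Xi,-i\xi\cdot\Xi),\qquad\Xi=\Bigl(\frac{i\xi w}{k^2}+(r-i\xi w)\frac{y_3^2}2\Bigr)\chi(\La y_3).$$
This field is divergence free and vanishes near $y_3=-1$. At $y_3=0$ it satisfies $\tau(\Phi)=r$ and $\Phi_3=w$. For a function of time, put
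$$\cN(v)=\La^{\frac32+\te}\bigl(\|v\|_{L^\infty}+\|v_t\|_{L^1}\bigr)+\La^{\te-\frac12}\bigl(\|v_t\|_{L^\infty}+\|v_{tt}\|_{L^1}+\xi_1^2\|v\|_{L^1}\bigr).$$
By scaling and by \eqref{J},
\begin{equation}\label{Phi}
\fn{\Phi(r,w)}\ls\La^{-1}\cN(r)+\om^{-1}\cN(w),\qquad\cN\bigl(JV|_{y_3=0}\bigr)\ls\La^{-1}\fn{V} .
\end{equation}
Now $r^\flat=k^2JV$ and $w^\flat=kJV'$ with $\fn{V}+\fn{V'}\ls\fn{JR}$. Hence
$$W^2=W^1-\Phi\bigl(r^\flat|_{y_3=0},w^\flat|_{y_3=0}\bigr)$$
solves both constraints and satisfies $\fn{W^2}\ls\fn{JR}$. Its third component at $y_3=0$ is $w:=JR_0|_{y_3=0}$.

\smallskip
\noindent$\bullet$ \underline{The normal trace.} The norm of $\YY$ also requires the normal trace to be integrable in time, which is not known for $w$. We split $w=w'+w''$, where $w''$ is the Fourier transform of $-\eta(N_3-1)$ for $k\le1$, and $w''=0$ for $k>1$. By Lemmas \ref{prod} and \ref{aux},
\begin{equation}\label{w2}
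\|w''\|_{L^1}\ls\|Y\|_\YY^2 .
\end{equation}
We claim that
\begin{equation}\label{w1}
\om^{-1}\La^{\frac32+\te}\bigl(\|w'\|_{L^\infty}+\|w'_t\|_{L^1}\bigr)+\om^{-1}\La^{\te-\frac12}\xi_1^2\|w'\|_{L^1}\ls\La^{-3}\|Y\|_\YY^2 .
\end{equation}
For $k>1$ the first term is bounded by \eqref{JR} and \eqref{elem}. For $k\le1$ we use that $\det\na X=\na X_3\cdot(\na X_1\times\na X_2)$, which gives $R_0=-\dv F$ with
$$F=Y_3(\na X_1\times\na X_2-e_3)+Y_1(\p_2Y_2,-\p_1Y_2,0).$$
In this formula $Y_1,Y_2,Y_3$ are the components of $Y$. The field $F$ vanishes at $y_3=-1$, and $F_3|_\Sigma=\eta(N_3-1)$. So \eqref{Jdiv} gives $w'=-J(i\xi\cdot F_\h-kF_3)|_{y_3=0}$, which contains a factor of size $k$. As $\|F\|_{\te,\infty}+\|F_t\|_{\te,1}\ls\|Y\|^2_\YY$, the first term of \eqref{w1} is under control.

For the second term, \eqref{piola} gives $\p_1R_0=-\dv V$ with $V=(\cC-Id)\p_1Y$ and $V_3|_\Sigma=\varpi$. By \eqref{Jdiv} and \eqref{J},
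$$\om^{-1}\La^{\te-\frac12}\xi_1^2|w|\ls\om^{-1}\La^{\te-\frac12}|\xi_1\widehat\varpi|+|\xi_1\widehat V|_\te .$$
Lemmas \ref{prod} and \ref{aux} give $[\om^{-1}\p_1\varpi]_{\te,1}+\|\p_1V\|_{\te,1}\ls\|Y\|_\YY^2$. Together with \eqref{w2}, this proves \eqref{w1}.

We cannot subtract $\Phi(0,w')$, because we have no bound on $w'_{tt}$. We smooth $w'$ in time by solving $v_t+\La^2v=\La^2w'$ with $v(0)=w'(0)$. Then
$$w'-v=\La^{-2}v_t,\qquad v_t(t)=\La^2\int_0^te^{-\La^2(t-s)}w'_t(s)\,ds .$$
It follows that $\|v\|_{L^\infty}\le\|w'\|_{L^\infty}$ and
$$\|v_t\|_{L^1}+\La^2\|w'-v\|_{L^1}+\La^{-2}\bigl(\|v_t\|_{L^\infty}+\|v_{tt}\|_{L^1}\bigr)\ls\|w'_t\|_{L^1}.$$
By \eqref{w1}, $\om^{-1}\cN(v)\ls\La^{-3}\|Y\|^2_\YY$. We define
$$\widehat W=W^2-\Phi(0,v).$$
The constraints still hold, and $\fn{\widehat W}$ is bounded by \eqref{Phi}. The normal trace is $w''+(w'-v)$. Its contribution to $\fn{\widehat W}_+$ is bounded by \eqref{w2}, \eqref{w1} and $\fw\ls\La$. All the operations above preserve real valued functions. If $Y(0)=0$, then $JR$, $JR_t$, $v$ and $v_t$ vanish at $t=0$, which gives the last assertion.
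\end{proof}

\begin{rmk}\label{r2}
Let $Z_0$ be small in $\|\cdot\|_{2+\te}$, divergence free, zero at $y_3=-1$, and such that $\tau(Z_0)|_\Sigma=0$. The equation $Y_0=Z_0+\cW(e^{-\La^2t}Y_0)|_{t=0}$ can be solved by contraction. It gives a displacement $Y_0=Z_0+O(\|Z_0\|_{2+\te}^2)$ which satisfies \eqref{adm}.
\end{rmk}

\section{The estimate of the source terms}\label{s6}

\begin{prop}\label{psrc}
The maps $f$ and $G$ given by \eqref{src} are quadratic in the norms $\|\cdot\|_{\te,1}$ and $[\,\cdot\,]^*_{1+\te,1}$ respectively.
\end{prop}

\begin{proof}
By Lemma \ref{prod}, $\|\cdot\|_{1+\te,\infty}$ is an algebra norm, and this algebra acts on all the spaces of that lemma. The quantities
$$\na Y,\quad\cC\cC^t-Id,\quad|\p_3X|^{-2}\p_3X-e_3,\quad\widetilde\cC-Id,\quad\mathcal A-Id,\quad M-Id$$
have norm $\ls\|Y\|_\YY$ in it. This proves the assertion for $f$ and for the first term of $G$. It remains to treat $P-P^\ell$.

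The operator $Id+\mathbb Q(M-Id)$ is inverted by the same Neumann series in each of the norms $\|\cdot\|_{s,p}$ and $\|\cdot\|^*_{s,p}$, $s\in\{\te,1+\te\}$. So the first equality in \eqref{vac} defines a gradient field $U$ with $\|U\|_{1+\te,\infty}\ls\|Y\|_\YY$. The second equality gives
\begin{equation}\label{U}
U-U^\ell=-\mathbb Q\bigl((M-Id)U\bigr)-\mathcal L\bigl(H\cdot N+H\cdot\na_\h\eta\bigr).
\end{equation}

\smallskip
\noindent$\bullet$ \underline{When $H_2\ne0$.} The function $H\cdot N+H\cdot\na_\h\eta$ is a sum of products of a component of $\na_\h\eta$ and a component of $\na_\h Y_\h$. By the last assertion of Lemma \ref{aux}, its norm $[\,\cdot\,]_{1+\te,1}$ is $\ls\|Y\|^2_\YY$. Then \eqref{vac} and \eqref{U} give
$$\|U\|^*_{1+\te,1}\ls\|Y\|_\YY,\qquad\|U-U^\ell\|^*_{1+\te,1}\ls\|Y\|_\YY^2 .$$
Since $P-P^\ell$ is the trace of $H\cdot(U-U^\ell)+H\cdot(\mathcal A^t-Id)U+\frac12|\mathcal A^tU|^2$, the claim follows from Lemma \ref{prod}.

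\smallskip
\noindent$\bullet$ \underline{When $H_2=0$.} Now the $L^1_t$ bound on $\eta$ is weaker by one derivative, and we use that $H$ is aligned with the frozen field. By \eqref{varpi}, $H\cdot N=-H_1(\p_1\eta+\varpi)$. So Lemma \ref{aux} and \eqref{vac} give $\|U\|^*_{1+\te,2}\ls\|Y\|_\YY$. Differentiating \eqref{U}, we get
$$\p_1(U-U^\ell)=-\mathbb Q\bigl((M-Id)\p_1U\bigr)-\mathbb Q(\p_1M\,U)+H_1\mathcal L\p_1\varpi .$$
By Lemma \ref{aux},
$$\|\p_1U^\ell\|_{\te,1}+\|\p_1M\|_{\te,2}\ls\|Y\|_\YY,\qquad\|\mathcal L\p_1\varpi\|_{\te,1}\ls\|Y\|_\YY^2 .$$
Lemma \ref{prod} then gives $\|\p_1U\|_{\te,1}\ls\|Y\|_\YY$, and next $\|\p_1(U-U^\ell)\|_{\te,1}\ls\|Y\|^2_\YY$.

Let $\Theta$ be the first component of $U-U^\ell$. As $U-U^\ell$ is a gradient, $\na\Theta=\p_1(U-U^\ell)$. By \eqref{elem}, $\om\La^{\frac12+\te}|\widehat\Theta(0)|\ls\om\La^\te|\widehat\Theta|_1\ls|\na\widehat\Theta|_\te$. Hence $[\Theta]^*_{1+\te,1}\ls\|Y\|_\YY^2$. Finally, on $\Sigma$ we have $e_1=\p_1\widetilde X-\p_1Y$ and $\mathcal A\p_1\widetilde X=e_1$, so that
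$$P-P^\ell=H_1\Theta-H_1\p_1Y\cdot\mathcal A^tU+\tfrac12|\mathcal A^tU|^2 .$$
The last two terms are estimated by Lemma \ref{prod} with $p_1=p_2=2$.
\end{proof}

\section{The proof of Theorems \ref{t1} and \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $Y\in\YY_T$ be small, with $(Y,Y_t)|_{t=0}=(Y_0,Y_1)$, and let $W=\cW(Y)$. We define $\mathcal T(Y)=Z+W$, where $Z$ solves \eqref{lin} with the data
\begin{equation}\label{data}
\begin{aligned}
&f=f(Y)-\bigl(W_{tt}-\Delta W_t-B_1^2\p_1^2W\bigr),\qquad G=G(Y)+(2\p_3\p_tW_3+\kappa W_3)|_\Sigma,\\
&Z_0=Y_0-W(0),\qquad Z_1=Y_1-W_t(0).
\end{aligned}
\end{equation}
By \eqref{adm} and \eqref{A}, $\widehat Z_0\in D(A)$. By \eqref{piola}, the field $W_t+(\cC-Id)Y_t$ is divergence free and vanishes at $y_3=-1$ for almost every $t$. Its Fourier transform is continuous in time with values in $L^2(I)$, so it belongs to $\cH$ at $t=0$ too. The transform of $\cC(0)Y_1$ lies in $\cH$ because $u_0$ is admissible. Subtracting, we get $\widehat Z_1\in\cH$.

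Thus $\mathcal T(Y)$ has the initial data $(Y_0,Y_1)$, and the fixed points of $\mathcal T$ are exactly the small solutions of \eqref{lag}. By Propositions \ref{pcor} and \ref{psrc} and the bound $|\kappa|\ls\fw$, the terms $f$, $G$, $W(0)$ and $W_t(0)$ in \eqref{data} are quadratic in the norms required by \eqref{L1}.

\smallskip
\noindent$\bullet$ \underline{Stability.} Let $\Gamma_0>0$ and $T=\infty$. Proposition \ref{plin} gives
\begin{gather*}
\|\mathcal T(Y)\|_\YY\le C_1\e+C\|Y\|_\YY^2,\\
\|\mathcal T(Y)-\mathcal T(Y')\|_\YY\le C(\|Y\|_\YY+\|Y'\|_\YY)\|Y-Y'\|_\YY .
\end{gather*}
Consider the closed set of all $Y$ with the given initial data and $\|Y\|_\YY\le2C_1\e$. If $C_1$ is large enough, it contains $e^{-\La^2t}(Y_0+t(Y_1+\La^2Y_0))$. For small $\e$, $\mathcal T$ is a contraction of this set, which gives the solution and its bound.

For almost every $\xi$, $\widehat Y(t)$ has a limit for $|\cdot|_{2+\te}$ and $\widehat Y_t(t)$ has a limit for $|\cdot|_\te$, because their time derivatives are integrable. Both limits are zero, since $\xi_1^2|\widehat Y|_\te$ and $|\widehat Y_t|_\te$ are integrable in time. These norms are bounded by $C\e\La^{-3}$, so \eqref{dec} follows by dominated convergence.

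\smallskip
\noindent$\bullet$ \underline{Uniqueness.} The space $\YY$ does not depend on $g$, and $\Gamma_0>0$ when $g=1$. For any $g$ we may regard \eqref{abs} as the equation with $g=1$ and the additional force $(1-g)\langle Z,\se\rangle\se$, which satisfies
\begin{equation}\label{extra}
\|\langle Z,\se\rangle\se\|_{\cD^\te}\ls\La^{1+\te}\|Z\| .
\end{equation}
Let $Y,Y'$ be two solutions of norm at most $\delta_0$, and let $Z=Y-\cW(Y)$, $Z'=Y'-\cW(Y')$. For small $\delta_0$ we have $\|Y-Y'\|_{\YY_t}\sim\|Z-Z'\|_{\YY_t}$, and Proposition \ref{plin} with $g=1$ gives
$$\|Z-Z'\|_{\YY_t}\ls\delta_0\|Z-Z'\|_{\YY_t}+\int_0^t\|Z-Z'\|_{\YY_s}ds .$$
So $Y=Y'$ by Gronwall's lemma.

\smallskip
\noindent$\bullet$ \underline{Instability.} Let $\Gamma_0<0$. We follow the scheme of Guo and Strauss \cite{GS}, with the variational growth estimate of Guo and Tice \cite{GT1}. Let $\gamma(\xi)$ be the least $\gamma\ge0$ such that $\gamma^2+\gamma A+K\ge0$. Since $K\ge-C\La$, we have $\gamma(\xi)\ls\La^{-1}$. On the nonempty open set $\{\Gamma<0\}$ we have $\kappa_1<0$, and hence $\gamma(\xi)>0$ because $\cV$ is dense in $\cH$. So $\gamma_*=\esup\gamma$ is positive and finite, and the set $\mathcal O=\{\gamma>\gamma_*/2\}$ is bounded.

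We first bound the growth of the linear flow. Let $Z$ solve \eqref{abs} with $F=0$ and $Z_0=0$. The energy identity and the definition of $\gamma_*$ give
$$\|Z_t\|^2+2\int_0^t\fa(Z_t)\le\|Z_1\|^2+\gamma_*^2\|Z\|^2+\gamma_*\fa(Z).$$
By the Cauchy--Schwarz inequality,
$$\gamma_*\frac d{dt}\|Z\|^2\le\gamma_*^2\|Z\|^2+\|Z_t\|^2,\qquad2\gamma_*\fa(Z)\le2\gamma_*^2\int_0^t\fa(Z)+2\int_0^t\fa(Z_t).$$
Adding the three inequalities, we see that $z=\|Z\|^2+\int_0^t\fa(Z)$ satisfies $z'\le2\gamma_*z+\gamma_*^{-1}\|Z_1\|^2$. Hence $z\ls e^{2\gamma_*t}\|Z_1\|^2$. Summing over unit time intervals, we get $\int_0^t\La\|Z\|\ls e^{\gamma_*t}\|Z_1\|$. We combine this with \eqref{extra} and with \eqref{duh} for $g=1$, and then use Duhamel's formula. For $Z_0=0$ and any $F$, we obtain on $(0,t)$
\begin{equation}\label{grow}
\fn{Z}_+\ls e^{\gamma_*t}\|Z_1\|_{\cD^\te}+\int_0^te^{\gamma_*(t-s)}\|F(s)\|_{\cD^\te}\,ds .
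\end{equation}

Next let $\xi\in\mathcal O$ and $\gamma=\gamma(\xi)$. The operator $\gamma^2+\gamma A+K$ has compact resolvent, so by the minimality of $\gamma$ it has a unit null vector $v_\xi$. This vector is a multiple of $(\gamma^2+\gamma A+\beta^2)^{-1}\sn$. We take the positive multiple, so that $v_{-\xi}=\overline{v_\xi}$. The equation $\gamma Av_\xi=-(\gamma^2+K)v_\xi$ gives first $\|Av_\xi\|\ls1$, and then $|v_\xi|_{2+\te}\ls1$ on $\mathcal O$. Thus
$$Y_0=0,\qquad\widehat Y_1=\e\,1_{\mathcal O}(\xi)\,v_\xi$$
are admissible data of size $\ls\e$. Let $Y^L$ be the solution of \eqref{abs} with these data and $F=0$. The function $\mathcal I(t)=\langle Y^L_t,v_\xi\rangle+\langle Y^L,(\gamma+A)v_\xi\rangle$ satisfies $\mathcal I'=\gamma\mathcal I$ and $\mathcal I(0)=\e$. Taking the essential supremum over $\mathcal O$, we get
\begin{equation}\label{low}
\|Y^L(t)\|_0+\|Y^L_t(t)\|_0\ge c\,\e e^{\gamma_*t}.
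\end{equation}

Fix a small $\delta>0$, and for $\e<\delta$ define $T$ by $\e e^{\gamma_*T}=\delta$. Put $|||Y|||=\sup_{t\le T}e^{-\gamma_*t}\|Y\|_{\YY_t}$. By \eqref{grow}, $|||Y^L|||\le C_2\e$. Let $Y$ have the above initial data and satisfy $|||Y|||\le2C_2\e$. Then $W(0)=W_t(0)=0$, and the force $F$ given by \eqref{data} obeys $\La^3\int_0^t\|F\|_{\cD^\te}\ls\e^2e^{2\gamma_*t}$. Splitting the integral in \eqref{grow} into unit intervals, we find
$$\|\mathcal T(Y)-Y^L\|_{\YY_t}\ls\e^2e^{2\gamma_*t}\le\delta\,\e e^{\gamma_*t},\qquad t\le T .$$
In the same way $|||\mathcal T(Y)-\mathcal T(Y')|||\ls\delta\,|||Y-Y'|||$. If $\delta$ is small, independently of $\e$, then $\mathcal T$ has a fixed point with $\|Y\|_{\YY_T}\le2C_2\delta\le\delta_0$. By \eqref{low},
$$\|Y(T)\|_0+\|Y_t(T)\|_0\ge c\delta-C\delta^2\ge c\delta/2=:\delta_1 .$$
This ends the proof of Theorem \ref{t2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
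Let $Y$ be given by Theorem \ref{t2}. The gradients of $X$ and $\widetilde X$ are continuous and uniformly close to $Id$. These two maps therefore form a bi-Lipschitz homeomorphism of $\R^2\times[-1,d]$ which fixes both walls. The surface $\Sigma(t)=X(t,\Sigma)$ is a $C^1$ graph, with $\phi\circ X_\h=\eta$. We define
$$u\circ X=Y_t,\qquad b\circ X=B_1\p_1X,\qquad h\circ\widetilde X=H+\mathcal A^tU ,$$
and transport $q$ by $X$.

The constraints in \eqref{lag} are $\det\na X=1$ and \eqref{orth}. They give $\dv u=0$ and the tangential stress condition. The identity $\cC(b\circ X)=B$ shows that $b$ is divergence free and tangent to the boundary. The identity $\p_t(b\circ X)=B_1\p_1Y_t$ is the induction equation. The remaining equations of \eqref{mhd} follow by reversing the computations of Section \ref{s2}. They hold almost everywhere, since $\na^2Y_t$, $Y_{tt}$, $\p_1^2Y$ and $\na q$ belong to $L^1_t(L^\infty(\R^2;L^2(I)))$.

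As $\om^{-1}\La^{-3}$ is integrable on $\R^2$,
$$\int_0^T\bigl(\|\na Y_t\|_{L^\infty}+\|\eta\|_{L^\infty}\bigr)dt\ls\|Y\|_{\YY_T} .$$
This gives the estimate in (1). From \eqref{vac} we also have $\|U(t)\|_{L^2}\ls\|Y(t)\|_{H^1}$. The convergence in (1) then follows from \eqref{dec}. Assertion (2) is that of Theorem \ref{t2}.
\end{proof}

\appendix

\section{The proof of Lemmas \ref{LP}, \ref{coer} and \ref{lap}}\label{app}

\begin{proof}[Proof of Lemma \ref{LP}]
By \eqref{stokes}, $|\Pi_jv|_i\ls2^{ij}\|\Pi_jv\|$ for $i=0,1,2,3$. Interpolating and summing in $j$, we obtain the first assertion. For the second one it suffices, by \cite[Section 3.5]{BL}, to prove
\begin{equation}\label{int}
\|\mathbb PF\|_{\cD^\te}\ls|F|_0^{1-\te}|F|_1^\te .
\end{equation}
Let $|F|_0=1$ and $\varrho=|F|_1\ge\La$. Write $v=\mathbb PF=F-\na\pi$. Then $\|v\|\le1$ and $\|\na\pi\|\le1$. From $\p_3^2\pi=k^2\pi+\dv F$ we get $|v|_1\ls\varrho$, and hence $|v(-1)|\ls\varrho^{1/2}$. For $L=2^j\ge\varrho$, set
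$$v^L=(\p_3\Xi,-i\xi\cdot\Xi),\qquad\Xi=v_\h(-1)\,(y_3+1)\,\chi(L(y_3+1)).$$
Then $v-v^L\in\cV$, $\|v^L\|\ls(\varrho/L)^{1/2}$ and $|v^L|_1\ls(\varrho L)^{1/2}$. Therefore
$$\|\Pi_jv\|\ls\|v^L\|+L^{-1}|v-v^L|_1\ls(\varrho2^{-j})^{1/2}.$$
For $2^j<\varrho$ we use $\|\Pi_jv\|\le1$. Since $0<\te<\frac12$, summation gives $\|v\|_{\cD^\te}\ls\varrho^\te$, which is \eqref{int}. The last two bounds of the lemma follow from \eqref{e}, \eqref{A} and \eqref{elem}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{coer}]
Let $\la=re^{i\varphi}$, $x'=rx$ and $z'=z/r$. The number to be estimated is
$$w=(x'+z')\cos\varphi+a+i(x'-z')\sin\varphi .$$
If $\cos\varphi\ge\frac12$, its real part suffices. Otherwise $|\sin\varphi|\ge\frac12$, and
$$x'+z'\le|x'-z'|+2\sqrt{xz}\le2|w|+2C_0a .$$
As $\cos\varphi\ge-\delta$, this gives $\operatorname{Re}w\ge a-2\delta|w|-2\delta C_0a$. If $4\delta C_0\le1$, we conclude that $a\le C|w|$, and then that $x'+z'\le C|w|$.
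\end{proof}

\begin{proof}[Proof of Lemma \ref{lap}]
We move the contour in the inversion formula to $\p S_\delta$. For $t>0$, Cauchy's theorem gives $\int_{\p S_\delta}\widetilde\zeta(\la)(1+\la t)^{-2}d\la=0$. Adding this and integrating by parts on both rays, we get
$$\zeta(t)=-\frac1{2\pi it}\int_{\p S_\delta}\widetilde\zeta'(\la)\Bigl(e^{\la t}-\frac1{1+\la t}\Bigr)d\la .$$
On $\p S_\delta$ the bracket is bounded by $C_\delta\min(|\la|t,(|\la|t)^{-1})$, so there are no boundary terms. The integral of this bound against $dt/t$ does not depend on $\la$, and the lemma follows from Fubini's theorem.
\end{proof}

\end{document}
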